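# The Exact Rate of Ill-Posedness of the Axisymmetric Euler Equations Beyond $L^{3,1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For axisymmetric Euler flows without swirl, Danchin showed that bounded vorticity stays bounded if $\omega_0/r\in L^{3,1}(\mathbb R^3)$. Bang and Cheskidov showed that this fails in $L^{3,q}$ for every $q>1$. We prove that it fails in every rearrangement class outside $L^{3,1}$, at every positive time, and for every weak solution obeying the energy inequality. We also determine the size of the failure. In $L^{3,q}$, $1<q\le\infty$, there is always a global solution with $\log|\omega|\lesssim(\log\frac1r)^{\frac34(1-\frac1q)}$ near the axis, and this exponent is optimal. For smooth data that are small in $L^{3,\infty}$, Danchin's bound on the amplification improves to $\exp\big(C(t\|\omega_0/r\|_{L^{3,1}})^{3/4}\big)$, and the power $3/4$ is optimal. For anti-parallel flows we find the sharp asymptotic constant. The upper bounds come from a flux identity for the square of the axial strain, which requires no sign condition or reflection symmetry.

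## 1. Introduction

We study the incompressible Euler equations on $\mathbb R^3$,
$$\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0, \tag{1.1}$$
with axisymmetric data without swirl. For such flows $\operatorname{curl}u=\omega e_\theta$, and $u$ is recovered from $\omega$ by the Biot–Savart law. The relative vorticity $\xi=\omega/r$ is transported. Hence a particle at distance $r(t)$ from the axis carries the vorticity
$$\omega(t)=\omega(0)\,r(t)/r(0). \tag{1.2}$$

### 1.1. Danchin's Estimate

Let $\xi^*$ be the decreasing rearrangement of $|\xi|$. We normalize the Lorentz norms by
$$\|\xi\|_{3,q}=\|s^{1/3}\xi^*(s)\|_{L^q(ds/s)}.$$
They are conserved by smooth flows. The inequality
$$|u^r/r|\le C\,|x|^{-2}*|\xi| \tag{1.3}$$
of Shirota–Yanagisawa [SY] (see also [Da]) therefore gives
$$\|\omega(t)\|_\infty\le\|\omega_0\|_\infty\exp\big(Ct\|\xi_0\|_{3,1}\big). \tag{1.4}$$
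On this basis Danchin [Da] proved global existence and uniqueness for $\omega_0\in L^\infty\cap L^{3,1}$ with $\xi_0\in L^{3,1}$.

### 1.2. Ill-Posedness in $L^{3,q}$

Kim and Jeong [KJ] used dyadic vortex rings to prove ill-posedness for $\xi_0\in L^{3,q}$ with $q$ large. Bang and Cheskidov [BC1, Theorems 1.1 and 1.2] reached every $q>1$. They obtained norm inflation, a datum with no solution in $L^\infty_t(L^1\cap L^\infty)$, and a distributional solution with $\operatorname{ess\,sup}_{0<t<T}\|\omega(t)\|_\infty=\infty$ for all $T>0$.

The main obstacle in both papers is that a stretched ring flattens and then produces little strain. In [BC1] this effect is called geometric self-slowdown.

These results leave three questions. Does some rearrangement-invariant condition between $L^{3,1}$ and $\bigcap_{q>1}L^{3,q}$ still propagate boundedness? What happens at a prescribed positive time? How much stretching survives the self-slowdown?

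### 1.3. Initial Data and Main Results

A *datum* is a bounded, compactly supported, axisymmetric function $\omega_0$. It is *smooth* if $\xi_0\in C_c^\infty(\mathbb R^3)$. A smooth datum has a unique global solution, with $u\in C^1_tH^k_x$ for all $k$ [MB, §4.3].

A datum is *anti-parallel* if it is odd in $z$ and nonpositive for $z>0$. Smooth solutions preserve this property, and the data of [BC1] have it. Put $\nu=1$ for anti-parallel data and $\nu=2$ otherwise. With $\mathrm B$ the Beta function, set
$$c_*=\frac{\mathrm B(5/6,\,5/3)}{3(4\pi)^{1/3}}\approx0.11 .$$

**Theorem 1.1 (Size of norm inflation).** *Let $t>0$.*

1. *Every nonzero smooth datum satisfies*
$$\log\frac{\|\omega(t)\|_\infty}{\|\omega_0\|_\infty}\le C\big(1+t\|\xi_0\|_{3,\infty}\big)^{1/4}\big(t\|\xi_0\|_{3,1}\big)^{3/4}.$$
2. *For each $\varepsilon>0$ there are $\eta,C_\varepsilon>0$, depending only on $\varepsilon$, such that $t\|\xi_0\|_{3,\infty}\le\eta$ implies*
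$$\log\frac{\|\omega(t)\|_\infty}{\|\omega_0\|_\infty}\le(1+\varepsilon)\,\nu^{1/4}\big(c_*t\|\xi_0\|_{3,1}\big)^{3/4}+C_\varepsilon .$$
3. *There are smooth anti-parallel data with $\|\omega_0^n\|_{L^1\cap L^\infty}+\|\xi_0^n\|_{3,q}\to0$ for all $q>1$ simultaneously, such that*
$$\log\|\omega^n(t)\|_\infty=(1+o(1))\big(c_*t\|\xi_0^n\|_{3,1}\big)^{3/4}\to\infty .$$

Outside $L^{3,1}$, a truncation of Danchin's norm takes its place. A *profile* is a nonincreasing function $f:(0,\infty)\to[0,\infty)$ that is zero for large $s$ and satisfies
$$M:=\sup_s s^{1/3}f(s)<\infty .$$
We call it *vanishing* if $s^{1/3}f(s)\to0$ as $s\to0$. This holds for $f=\xi_0^*$ whenever $\xi_0\in L^{3,q}$ with $q<\infty$. Define
$$D(\rho)=\int_{\rho^3}^\infty f(s)\,s^{-2/3}\,ds .$$

When $D(0)=\infty$, we measure the singularity of a vector field $v\in L^2$ by
$$\beta(v)=\inf\Big\{\beta\ge0:\ |\operatorname{curl}v|\le e^{\beta D(r)^{3/4}}\text{ on }\{0<r<\rho\}\text{ for some }\rho>0\Big\}.$$
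The inequality includes the requirement that $\operatorname{curl}v$ be a function on that set, and $\inf\emptyset=\infty$. In particular, $\beta(v)>0$ implies $\operatorname{curl}v\notin L^\infty$.

An *admissible solution* is a distributional solution of (1.1) that is weakly continuous in time with values in $L^2$ and satisfies $\|u(t)\|_2\le\|u_0\|_2$ for all $t$. It need not have any symmetry.

**Theorem 1.2 (Rate of instantaneous blow-up).** *Let $f$ be a profile with $D(0)=\infty$.*

1. *Every datum with $\xi_0^*\le f$ has a global admissible solution, axisymmetric without swirl, such that for every $t>0$*
$$|\omega(x,t)|\le C_{t,M}\|\omega_0\|_\infty\exp\Big(C(1+tM)^{1/4}\big(tD(r)\big)^{3/4}\Big)\quad\text{for a.e. }x. \tag{1.5}$$
*If $f$ is vanishing, then also $\beta(u(t))\le\nu^{1/4}(c_*t)^{3/4}$.*
2. *For each $\delta>0$ there is an anti-parallel datum $\omega_0\in C(\mathbb R^3)\cap C^\infty(\mathbb R^3\setminus\{0\})$, supported in $B_\delta$, with $\|\omega_0\|_\infty\le\delta$ and $\xi_0^*\le f$, with the following property. Every admissible solution satisfies*
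$$\beta(u(t))\ge c\,\big(t/(1+tM)\big)^{3/4}$$
*at every $t>0$ at which it is defined. If $f$ is vanishing, then $\beta(u(t))\ge(c_*t)^{3/4}$.*

For a vanishing profile, the solution from part 1 with the datum from part 2 therefore satisfies
$$\operatorname*{ess\,lim\,sup}_{r\to0}\frac{\log|\omega(x,t)|}{D(r)^{3/4}}=(c_*t)^{3/4}\qquad\text{for every }t>0 .$$

**Corollary 1.3.**

1. *Let $g:(0,1)\to[0,\infty)$ be nonincreasing with $\int_0^1g(s)s^{-2/3}ds=\infty$. There is a continuous datum with $\xi_0^*\le g\mathbf 1_{(0,1)}$ such that every admissible solution has $\operatorname{curl}u(t)\notin L^\infty$ at every $t>0$.*
2. *Let $1<q\le\infty$ and $\gamma_q=\frac34(1-\frac1q)$. Every datum with $\xi_0\in L^{3,q}$ has a global admissible solution with*
$$|\omega(x,t)|\le\exp\Big(C_{t,\omega_0}\big(1+\log_+\tfrac1r\big)^{\gamma_q}\Big).$$
*In particular, $\omega(t)\in L^p_{\rm loc}$ for all $p<\infty$. There are data with $\|\omega_0\|_{L^1\cap L^\infty}+\|\xi_0\|_{3,q}$ arbitrarily small for which no admissible solution satisfies such a bound with a smaller exponent at any $t>0$.*

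**Remark 1.1.** By part 1 and Danchin's theorem, a rearrangement-invariant function space for $\omega_0/r$ propagates bounded, compactly supported vorticity if and only if it is contained in $L^{3,1}_{\rm loc}$. The Yudovich-type solutions of [BC1] have $u\in L^\infty_t(H^1\cap L^\infty)\cap C_tL^2$ by [BC1, Lemma 4.1], so they conserve energy and are admissible. Thus the results above contain both main theorems of [BC1].

**Remark 1.2.** For data that are not anti-parallel, we determine the best constant only up to the factor $2^{1/4}$. For non-vanishing profiles, the two bounds in Theorem 1.2 have the same order in $t$ only when $tM\lesssim1$. We make no uniqueness claim.

### 1.4. Main Idea: A Flux Identity for the Strain

This subsection is heuristic. Near a particle on the axis, the velocity is close to a linear strain. This strain preserves $\lambda=(r^2|z|)^{1/3}$ and translates $\tau=\frac13\log(|z|/r)$. Vorticity generates strain only while it crosses the window $|\tau|\lesssim1$.

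Label the scales by $\sigma=D(\lambda)$, and let $A(\sigma,t)$ be the time integral of the strain at scale $\sigma$. Up to constants, one expects
$$\partial_\sigma\partial_tA=G(\sigma,A),\qquad \int|G(\sigma,a)|^3\,da\le1 .$$
Here $G$ describes how the vorticity is distributed in $\tau$, and the constraint expresses $\xi_0^*\le f$. Multiplying by $\partial_tA$ gives
$$\partial_\sigma\int_0^T(\partial_tA)^2dt=2\int_0^{A(\sigma,T)}G(\sigma,a)\,da\le2|A(\sigma,T)|^{2/3}\le2\Big(T\int_0^T(\partial_tA)^2dt\Big)^{1/3}.$$
Hence $|A|\lesssim(T\sigma)^{3/4}$.

Equality requires a strain that is constant in time. Our data achieve this by storing vorticity uniformly over a long range of $\tau$. Fresh vorticity then enters the window as fast as flattened vorticity leaves it.

### 1.5. Comparison with Related Work

Proposition 2.1 belongs to the family of key lemmas that began with Kiselev–Šverák [KS]. The axisymmetric versions in [KJ, Lemma 2.1] and [BC1, Proposition 2.1] assume odd symmetry, and their errors involve $\|\omega\|_\infty$. Ours involves only conserved quantities.

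Reductions to a scale-dependent hyperbolic strain appear in [KT, El]. The productive window comes from [BC1, §1.8], as does the summation over scales that produces the square of the strain. In [BC2], an angular flux is used to bound the strain from below in a finite-time blow-up construction. We use a flux to bound it from above. Following most particles rather than all of them is in the spirit of [CD]. Letting a large deformation act on a small perturbation, and then gluing infinitely many such pieces, follows Bourgain–Li [BL].

Shao–Wei–Zhang [SWZ] proved global regularity at the $C^{1/3}$ endpoint for the vorticity. The long-time improvements of (1.4) in [LJ, Eg] assume $\xi_0\in L^p$ for some $p>3$, together with further hypotheses. They concern a different regime from the critical one studied here.

### 1.6. Notation Conventions and Outline

The constants $C,c>0$ are absolute unless a dependence is displayed. We write $Ly=(y_1,y_2,-2y_3)$, $a_-=\max\{-a,0\}$, and $\hat\xi=-\operatorname{sgn}(z)\,\xi$.

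Section 2 contains the fixed-time estimates. Section 3 proves the upper and lower bounds for smooth solutions, and Theorem 1.1. Section 4 proves Theorem 1.2 and Corollary 1.3.

## 2. Outer-Region Dominance in a Rearrangement Class

### 2.1. Scale-by-Scale Size of a Profile

Fix a profile $f$ and let $F(s)=\int_0^sf$, a concave function. Write $\xi\prec f$ if $\int_E|\xi|\le F(|E|)$ for every measurable set $E$. This follows from $\xi^*\le f$. It is preserved by volume-preserving maps and by mollification.

Let $w(x)=6(1-x)_+$ and $\Phi(x)=\int_0^xx'w(x')\,dx'$. Then $\Phi(x)\le3x^2$, and $\Phi=1$ on $[1,\infty)$. Define
$$m(\rho)=\frac6{\rho^2}\int_0^1F(x^3\rho^3)\,dx=\frac1{\rho^2}\int_0^\infty f(s)\,w(s^{1/3}/\rho)\,ds,$$
$$\bar m(\rho)=\int_0^1m(x\rho)\frac{dx}{\sqrt x},\qquad \mu(\rho)=\sup_{\rho'>0}m(\rho')\min\{1,(\rho/\rho')^{1/2}\}.$$
The following properties are immediate from the definitions and the concavity of $F$.

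- We have $\rho^{-2}F(\rho^3)\le m(\rho)\le\mu(\rho)\le3M$.
- The function $\rho^2m(\rho)$ is nondecreasing and $m(\rho)/\rho$ is nonincreasing. The same holds for $\bar m$.
- The function $\mu$ is nondecreasing, and $\mu(a\rho)\le a^{1/2}\mu(\rho)$ for $a\ge1$.
- We have $\mu(0+)\le3\limsup_{s\to0}s^{1/3}f(s)$. This is zero for a vanishing profile.

We also have
$$|D(\rho)-D(\rho')|\le3M|\log(\rho/\rho')|. \tag{2.1}$$
Fubini's theorem gives $\int_\rho^\infty m(\rho')\,d\rho'/\rho'=\int f(s)s^{-2/3}\Phi(s^{1/3}/\rho)\,ds$. Together with (2.1), this yields
$$\int_\rho^\infty m(\rho')\frac{d\rho'}{\rho'}\le D(\rho)+CM,\qquad \int_\rho^\infty\bar m(\rho')\frac{d\rho'}{\rho'}\le C\big(D(\rho)+M\big). \tag{2.2}$$
If $\xi\prec f$, then $\xi^*(s)\le s^{-1/3}m(s^{1/3})$. The embedding $L^{2,1}\subset L^2$ therefore gives
$$\|\xi\|_{L^2(E)}\le C\rho^{1/2}\bar m(\rho)\qquad\text{whenever }|E|\le4\pi\rho^3. \tag{2.3}$$

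### 2.2. Hyperbolic Coordinates and the Truncated Strain

In each half-space write
$$r=\lambda e^{-\tau},\qquad |z|=\lambda e^{2\tau}.$$
Then $Ly\cdot\nabla\lambda=0$, $Ly\cdot\nabla\tau=-1$, and $\lambda\le|y|\le\sqrt2\,\lambda e^{2|\tau|}$. The volume element in each half-space is $6\pi\lambda^2d\lambda\,d\tau$. Hence
$$|\{\lambda<\rho,\ \tau\in I\}|=4\pi\rho^3|I|. \tag{2.4}$$

Differentiating the Biot–Savart law at the origin gives $\nabla u(0)=\big(\int\kappa\hat\xi\,dy\big)L$, where
$$\kappa=\frac3{8\pi}\frac{r^2|z|}{|y|^5}=\frac{k(\tau)}{\lambda^2},\qquad k(\tau)=\frac3{8\pi}\big(e^{-2\tau}+e^{4\tau}\big)^{-5/2}.$$
Note that $k(\tau)\le Ce^{-5|\tau|}$ and $|k'|\le10k$. The substitution $x=e^{6\tau}$ shows that
$$k_0:=\int_{\mathbb R}k=\frac{\mathrm B(5/6,5/3)}{16\pi},\qquad\text{so}\qquad c_*=\tfrac43(4\pi)^{2/3}k_0. \tag{2.5}$$

Define the truncated strain and its density by
$$S(\rho)=\int\Phi(\lambda/\rho)\,\kappa\hat\xi\,dy,\qquad b(\rho)=-\rho S'(\rho)=\frac1{\rho^2}\int w(\lambda/\rho)\,k(\tau)\,\hat\xi\,dy .$$
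Since $w(\lambda/\rho)=6\int_0^1\mathbf 1_{\{\lambda<x\rho\}}dx$, formula (2.4) gives, for $\xi\prec f$,
$$\frac1{\rho^2}\int_{\{\tau\in I\}}w(\lambda/\rho)|\xi|\,dy\le Q_\rho(|I|), \tag{2.6}$$
where
$$Q_\rho(J):=\frac6{\rho^2}\int_0^1F(4\pi Jx^3\rho^3)\,dx=(4\pi J)^{2/3}\,m\big((4\pi J)^{1/3}\rho\big).$$
The function $Q_\rho$ is concave and nondecreasing, with $Q_\rho(0)=0$. If the integral in (2.6) is restricted to one half-space, it is at most $Q_\rho(|I|/2)$.

**Proposition 2.1.** *Let $\xi\in C_c^\infty(\mathbb R^3)$ be axisymmetric with $\xi\prec f$. Put $U=u-u(0)$ and*
$$\mathcal E(y)=\Big|\frac{U^r}r-S(|y|)\Big|+\Big|\frac{U^z}z+2S(|y|)\Big|.$$
*Then, for all $\rho>0$ and $a\in\mathbb R$,*
$$|b(\rho)|\le Cm(\rho), \tag{2.7}$$
$$|U(y)-S(\rho)Ly|\le C\mu(\rho)\rho\qquad\text{for }|y|\le\rho, \tag{2.8}$$
$$|u^r(y)/r-S(|y|)|\le C\mu(|y|)\big(1+\log(|y|/r)\big), \tag{2.9}$$
$$\|\mathcal E\|_{L^2(\lambda<\rho,\ |\tau-a|\le1)}\le Ce^{3a_-}\mu(\rho e^{2|a|})\,\rho^{3/2}. \tag{2.10}$$

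The point of (2.10) is that the logarithm in (2.9) disappears on average, however close the region is to the axis.

*Proof.* Estimate (2.7) follows by applying (2.6) to unit intervals and using the decay of $k$. For the other estimates, split $u=u_1+u_2$ according to $\xi_1=\xi\mathbf 1_{\{|y|<4\rho\}}$ and $\xi_2=\xi-\xi_1$.

**Step 1: the outer part.** On $B_{2\rho}$,
$$|\nabla^2u_2|\le C\int|\xi_2||y|^{-3}dy\le C\sum_{j\ge0}\frac{m(2^j\rho)}{2^j\rho}\le\frac{C\mu(\rho)}\rho .$$
Also $\nabla u_2(0)=S_0L$, where $S_0=\int_{|y|\ge4\rho}\kappa\hat\xi$. We have $\Phi(\lambda/\rho)\kappa\le C\rho^{-2}$ and $(1-\Phi(\lambda/\rho))\kappa\le C\rho^3|y|^{-5}$. Use the first bound inside $B_{4\rho}$ and the second outside. This gives $|S_0-S(\rho)|\le C\mu(\rho)$.

Thus $\nabla u_2=S(\rho)L+O(\mu(\rho))$ on $B_{2\rho}$. Since $u_2^r$ vanishes on the axis, also $u_2^r/r=S(\rho)+O(\mu(\rho))$ there.

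**Step 2: the inner part.** The bound on $\xi^*$ gives $\|\xi_1\|_{5/2}\le C\mu(\rho)\rho^{1/5}$. Let $d_\pm^2=(r_x\pm r_y)^2+(z_x-z_y)^2$. The angular average of $r_y|x-y|^{-2}$ equals $r_y/(d_-d_+)$, which is at most $1/d_-$. Therefore
$$|u_1(x)|\le C\|\xi_1\|_{5/2}\,\|1/d_-\|_{L^{5/3}(B_{4\rho})}\le C\mu(\rho)\rho .$$
With Step 1, this proves (2.8).

Next write $x=(x_h,z)$, and apply Young's inequality in $z$ to (1.3):
$$\Big\|\frac{u_1^r}r(x_h,\cdot)\Big\|_{L^{5/2}(\mathbb R)}\le C\int_{|y_h|<4\rho}\frac{\|\xi_1(y_h,\cdot)\|_{L^{5/2}(\mathbb R)}}{|x_h-y_h|}\,dy_h\le C\mu(\rho)\rho^{2/5}.$$
With Step 1, this gives
$$\int_{-\rho}^\rho\Big|\frac{u^r(r,z)}r-S(\rho)\Big|^2dz\le C\mu(\rho)^2\rho\qquad\text{for every }0<r\le\rho. \tag{2.11}$$

**Step 3: proof of (2.10).** Consider the cell $\{\rho'/2<\lambda\le\rho',\ |\tau-a|\le1\}$, whose volume is $C\rho'^3$.

If $a\ge0$, then $|y|\sim|z|\sim\rho'e^{2a}$ and $r\le C\rho'e^{-a}$ on the cell. Estimate the vertical term of $\mathcal E$ by (2.8). Estimate the radial term by integrating (2.11) over the horizontal disc, using (2.7) to compare $S$ at comparable scales. The integral of $\mathcal E^2$ over the cell is then at most $C\mu(\rho'e^{2a})^2\rho'^3$.

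If $a<0$, then $|y|\sim r\sim\rho'e^{|a|}$ and $|y|/|z|\le Ce^{3|a|}$, so (2.8) suffices. In both cases, summing over $\rho'=2^{-j}\rho$ proves (2.10).

**Step 4: proof of (2.9).** Let $\tilde S$ be the truncated strain computed with origin $(0,0,z)$. By (2.8) for that origin and by (2.7),
$$|u^r(y)/r-\tilde S(2|y|)|\le C\mu(|y|)\big(1+\log(|y|/r)\big).$$
The point with cylindrical coordinates $(|y|,z)$ lies within distance $2|y|$ of both origins. Applying (2.8) to $u^r$ at this point, once for each origin, gives $|\tilde S(2|y|)-S(2|y|)|\le C\mu(|y|)$. Another use of (2.7) completes the proof. ∎

## 3. Norm Inflation

### 3.1. Setting and Roadmap

Consider a smooth solution on $[0,T]$ with $\xi_0\prec f$. Choose a fluid particle on the axis and use it as a moving origin. In this frame
$$\partial_t\xi+U\cdot\nabla\xi=0,$$
and Proposition 2.1 applies at each time.

Let $0<\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is a small absolute constant. We assume that $\rho_1>0$ and $\eta$ satisfy
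$$T\bar\mu\le\eta\le\varepsilon^2,\qquad\bar\mu:=\mu(\rho_1). \tag{3.1}$$
Define
$$N(\rho)=\Big(\varepsilon^{-4}+T\int_0^TS(\rho,t)^2dt\Big)^{1/2},\qquad K=\varepsilon^{-2}+TD(\rho_1)+TM .$$
Then $\int_0^T|S(\rho,t)|\,dt\le N(\rho)$. From (2.2) and (2.7),
$$N(\rho)\le CK\quad(\rho\ge\rho_1),\qquad|\rho N'(\rho)|\le C\eta\quad(\rho\le\rho_1). \tag{3.2}$$
It follows that $\rho e^{4N(\rho)}$ is increasing on $(0,\rho_1]$ and tends to $0$ as $\rho\to0$. Let $\rho_2<\rho_1$ be the point where it equals $\rho_1$. Since $\log(\rho_1/\rho_2)=4N(\rho_2)$, (3.2) yields
$$N\le2N(\rho_1)\le CK\ \text{ on }[\rho_2,\rho_1],\qquad\rho_2\ge\rho_1e^{-CK}. \tag{3.3}$$

We show that $N$ controls trajectories (§3.2), derive a flux estimate (§3.3), and use it to bound $N$ (§3.4). We then construct data that saturate the bound (§3.5).

### 3.2. Control of Trajectories

**Lemma 3.1.** *Let $\rho\le\rho_2$. Suppose that a trajectory satisfies $\rho\le|y(t_0)|\le2\rho$ for some $t_0\in[0,T]$. Then*
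$$\big|\log(|y(t)|/\rho)\big|\le3N(\rho)\qquad\text{on }[0,T].$$
*If also $r(t_0)=\rho$, then*
$$\Big|\log\frac{r(t)}\rho-\int_{t_0}^tS(\rho,t')\,dt'\Big|\le C\eta N(\rho)\qquad\text{on }[0,T].$$

*Proof.* Write $N=N(\rho)$ and $X=|\log(|y|/\rho)|$. While $X\le4N$ we have $|y|\le\rho_1$. Then (2.7) and (2.8) give $|X'|\le2|S(\rho,t)|+C\bar\mu N$. Hence $X\le\log2+2N+C\eta N\le3N$, and the first claim follows by continuity.

By (2.7), (2.9) and the first claim,
$$\Big|\frac d{dt}\log r-S(\rho,t)\Big|\le C\bar\mu\big(N+|\log(r/\rho)|\big).$$
Grönwall's inequality gives $|\log(r/\rho)|\le CN$. Substituting this on the right and integrating proves the second claim. ∎

### 3.3. The Flux Estimate

Fix $\rho\le\rho_2$. Write $N=N(\rho)$ and $W=\varepsilon N$, and set
$$A(t)=\int_0^tS(\rho,t')\,dt',\qquad p(t)=\max_{[0,T]}A-A(t).$$
The total variation of $A$ is at most $N$. Therefore
$$0\le p\le N,\qquad p(0)+p(T)\le N. \tag{3.4}$$

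Let $\psi(\cdot,t)$ equal $1$ on $[0,p(t)]$, decrease linearly to $0$ on $[p(t),p(t)+W]$, and vanish elsewhere. Define
$$g(\cdot,t)=k*\psi(\cdot,t),\qquad H(t)=\frac1{\rho^2}\int w(\lambda/\rho)\,g(\tau,t)\,\hat\xi(y,t)\,dy .$$
Thus $H$ is a weighted amount of the vorticity stored between the window $|\tau|\lesssim1$ and the axis. By (2.6),
$$|H(t)|\le k_0\,Q_\rho\big(p(t)+W\big). \tag{3.5}$$

**Lemma 3.2.** *We have*
$$\int_0^TS(\rho,t)\,b(\rho,t)\,dt\le H(0)-H(T)+C\varepsilon N^{2/3}\,\bar m(N^{1/3}\rho).$$

*Proof.* Since $p'=-S(\rho,t)$, we have $(\partial_t-S(\rho,t)\partial_\tau)\psi=-S(\rho,t)\delta_0$. Hence
$$\big(\partial_t+S(\rho,t)\,Ly\cdot\nabla\big)\big(w(\lambda/\rho)g\big)=-S(\rho,t)\,w(\lambda/\rho)\,k(\tau).$$
The function $\operatorname{sgn}(z)w(\lambda/\rho)g$ is bounded. By the decay of $k$, it is locally Lipschitz away from the origin, with gradient $O(1/|y|)$. We may therefore test the transport equation with it.

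Decompose
$$U-S(\rho)Ly=\big(U-S(|y|)Ly\big)+\big(S(|y|)-S(\rho)\big)Ly.$$
The first term moves $\log\lambda$ and $\tau$ at speed at most $\mathcal E$. The second moves only $\tau$. Consequently,
$$|H'+Sb|\le\frac C{\rho^2}\int_{\{\lambda<\rho\}}|\xi|\Big(g\,\mathcal E+|\partial_\tau g|\big(\mathcal E+|S(|y|)-S(\rho)|\big)\Big)dy. \tag{3.6}$$

For $J\in\{1,2N\}$ let $E_{a,J}=\{\lambda<\rho,\ a\le\tau\le a+J\}$ and $\Theta_J=\int k(a)\mathbf 1_{E_{a,J}}\,da$. On $\{\lambda<\rho\}$,
$$g\le\Theta_{2N},\qquad|\partial_\tau g|\le C\Theta_1+W^{-1}\Theta_{2N}.$$
Since $\rho e^{4N}\le\rho_1$, we have $\mu(\rho e^{2|\tau|})\le\bar\mu e^{|a|}$ on $E_{a,J}$. Summing the square of (2.10) over unit intervals gives
$$\|\mathcal E\|_{L^2(E_{a,J})}\le C\bar\mu e^{4|a|}(J\rho^3)^{1/2}.$$
By (2.7), $|S(|y|)-S(\rho)|\le C\bar\mu e^{|a|}\big(\log(\rho/\lambda)+|a|+J\big)$ on $E_{a,J}$. Hence
$$\|S(|y|)-S(\rho)\|_{L^2(E_{a,J})}\le C\bar\mu e^{4|a|}J\,(J\rho^3)^{1/2}.$$
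Finally, (2.3) and (2.4) give
$$\|\xi\|_{L^2(E_{a,J})}\le C(J\rho^3)^{1/6}\,\bar m(J^{1/3}\rho).$$

Apply the Cauchy–Schwarz inequality in (3.6), and use $\int k(a)e^{4|a|}da<\infty$. We obtain
$$|H'+Sb|\le C\bar\mu\Big(\bar m(\rho)+\Big(1+\frac NW\Big)N^{2/3}\bar m(N^{1/3}\rho)\Big)\le\frac{C\bar\mu}\varepsilon N^{2/3}\bar m(N^{1/3}\rho).$$
Integrating in time and using $T\bar\mu\le\varepsilon^2$ proves the lemma. ∎

### 3.4. The Upper Bound

**Proposition 3.3.** *Assume (3.1). There is an absolute constant $C_0$ such that, for every choice of moving origin and every $\rho>0$,*
$$N(\rho)\le(1+C_0\varepsilon)\,\nu^{1/4}\big(c_*TD(\rho)\big)^{3/4}+CK. \tag{3.7}$$
*Moreover, every trajectory with $0<r(T)\le\rho_1e^{-CK}$ satisfies*
$$\Big|\log\frac{r(T)}{r(0)}\Big|\le(1+C\varepsilon)\,\nu^{1/4}\big(c_*TD(r(T))\big)^{3/4}+CK. \tag{3.8}$$

*Proof.* By (3.2) and (3.3), it suffices to prove (3.7) for $\rho\le\rho_2$.

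**Step 1: a differential inequality.** Suppose that at some scale $\rho\le\rho_2$,
$$H(0)-H(T)\le(1+2\varepsilon)\,j\,k_0\,Q_\rho(N/i)+Cm(\rho), \tag{3.9}$$
where $(j,i)$ is one of $(2,2)$, $(1,1)$, $(2,4)$. The definition of $N$ gives
$$-\rho\,\partial_\rho N^{4/3}=\tfrac43TN^{-2/3}\int_0^TSb\,dt.$$
Lemma 3.2, (2.5), and $N^{-2/3}\le\varepsilon$ then yield
$$-\rho\,\partial_\rho N^{4/3}\le(1+2\varepsilon)\frac j{i^{2/3}}\,c_*T\,m(\tilde\rho)+C\varepsilon T\big(\bar m(N^{1/3}\rho)+m(\rho)\big), \tag{3.10}$$
where $\tilde\rho=(4\pi N/i)^{1/3}\rho$.

Both $\tilde\rho$ and $N^{1/3}\rho$ exceed $\rho$. By (3.2), the derivatives of their logarithms with respect to $\log\rho$ are at least $1-C\eta$. We may therefore use them as integration variables, at the cost of a factor $1+C\eta$.

**Step 2: general data.** By (3.4), (3.5), and the concavity of $Q_\rho$, inequality (3.9) holds at every scale with $(j,i)=(2,2)$. Integrate (3.10) from $\rho$ to $\rho_2$ and use (2.2):
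$$N(\rho)^{4/3}\le N(\rho_2)^{4/3}+(1+C\varepsilon)\,2^{1/3}c_*TD(\rho)+CTM .$$
This proves (3.7) with $\nu=2$.

**Step 3: anti-parallel data.** By reflection, we may assume that the moving origin lies at height $h(t)\ge0$ above the symmetry plane. In the moving frame, $\hat\xi\le0$ in the slab $\{-h(t)<z<0\}$, and $\hat\xi\ge0$ elsewhere. The region $\tau\notin[0,2N]$ contributes at most $Cm(\rho)$ to $|H|$, by (2.6) and the decay of $k$. We divide $(0,\rho_2]$ into three consecutive intervals, some of which may be empty.

*Large scales: $\rho\ge h(T)$.* At time $T$, the part of the slab with $\tau\ge0$ lies in $B_{2\rho}$. Hence $-H(T)\le Cm(\rho)$. By (3.5), inequality (3.9) holds with $(j,i)=(1,1)$.

*Small scales: $\rho<h(T)$ and $\rho e^{4N(\rho)}\le h(0)$.* At time $0$, the lower half of $\{\lambda<\rho,\ \tau\le2N\}$ lies in the slab. Up to $Cm(\rho)$, only the upper half-space therefore contributes positively to $H(0)$. Only the lower half-space contributes negatively to $H(T)$. Thus
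$$H(0)-H(T)\le k_0Q_\rho\Big(\frac{p(0)+W}2\Big)+k_0Q_\rho\Big(\frac{p(T)+W}2\Big)+Cm(\rho),$$
and (3.9) holds with $(j,i)=(2,4)$.

*Intermediate scales: $\rho<h(T)$ and $\rho e^{4N(\rho)}>h(0)$.* Let $\rho<\rho'$ be two such scales. We claim that $h(0)\ge\rho'e^{-3N(\rho')}$. This is clear if $h(0)\ge\rho'$. Otherwise $h(t_0)=\rho'$ for some $t_0$, and we apply Lemma 3.1 to the particle at the centre of symmetry. It follows that $\log(\rho'/\rho)\le4N(\rho)+3N(\rho')$. By (3.2), $N(\rho)\le(1+C\eta)N(\rho')$.

On the large and small scales, $ji^{-2/3}\le1$. The map $\rho\mapsto\tilde\rho$ is increasing on their union, so its two images do not overlap. Integrate (3.10) over these two intervals as in Step 2, and lose a factor $1+C\eta$ across the intermediate one. This proves (3.7) with $\nu=1$.

**Step 4: trajectories.** Choose as origin the axis particle that has the same height as the given particle at time $T$. Then (3.8) follows from (3.3), (3.7), and Lemma 3.1 with $t_0=T$ and $\rho=r(T)$. ∎

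### 3.5. Data That Saturate the Upper Bound

We say that $\xi$ is *subordinate to $f$ on* a set $J\subset(0,\infty)$ if
$$|\{|\xi|>a\}|\le|\{s\in J:f(s)>a\}|\qquad\text{for all }a>0 .$$
This implies $\xi^*\le f$. If functions with disjoint supports are subordinate to $f$ on disjoint sets, then their sum is subordinate to $f$ on the union.

**Proposition 3.4.** *For each small $\varepsilon>0$ there is $\eta_\varepsilon>0$ with the following property. Let $f$ be a profile with $D(0)=\infty$, let $T>0$ satisfy $T\mu(0+)<\eta_\varepsilon$, and let $0<\delta\le1$. There are $\rho_*\in(0,\delta)$ and a smooth anti-parallel datum $r\xi^\flat$ such that:*

1. *$\xi^\flat$ is supported in $B_\delta\setminus\{rz=0\}$ and is subordinate to $f$ on a compact subinterval of $(0,\delta)$. Moreover, $\|r\xi^\flat\|_\infty\le\delta$ and $\|\xi^\flat\|_{3,1}\le D(\rho_*)+3$.*
2. *Consider any smooth anti-parallel datum with $\xi_0\prec f$ and $|\xi_0|\ge|\xi^\flat|$. For every $t\in[(1-\varepsilon)T,T]$ there is $x_t\in B_\delta$ with $r(x_t)\ge\rho_*$ and*
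$$\log|\omega(x_t,t)|>(1-C\varepsilon)\big(c_*TD(\rho_*)\big)^{3/4}.$$

*Proof.* We use the centre of symmetry as origin. Then $\hat\xi=|\xi|$ and $b\ge0$, so $S$ is nonnegative and nonincreasing in $\rho$.

Choose $R=R(\varepsilon)\ge1$ with $\int_{-R}^Rk\ge(1-\varepsilon)k_0$ and $\Phi(e^{-R})\le\varepsilon$. The number $\eta=\eta_\varepsilon\le\varepsilon^2$ is specified in Step 2. Fix $\rho_1$ with $T\mu(\rho_1)\le\eta$.

**Step 1: the datum.** For small $s$ put
$$d(s)=D(s^{1/3}),\qquad\ell(s)=(1+2C_0\varepsilon)\big(c_*Td(s)\big)^{3/4}.$$
Define an increasing function $s(\lambda)$ and a nonincreasing function $\varphi$ by
$$\lambda^3=\int_0^{s(\lambda)}\frac{ds'}{4\pi\ell(s')},\qquad\varphi(\lambda)=f(s(\lambda)).$$
For small $\rho^*$ let
$$\Omega=\{0<\lambda<\rho^*,\ -R-3<\tau<\ell(s(\lambda))-R-3\}.$$
Since $12\pi\lambda^2\ell\,d\lambda=ds$, the map $y\mapsto s(\lambda(y))$ sends Lebesgue measure on $\Omega$ to Lebesgue measure on $(0,s(\rho^*))$.

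The function $\ell$ is nonincreasing. Hence, with $s=s(\lambda)$,
$$\frac s{8\pi\ell(s/2)}\le\lambda^3\le\frac s{4\pi\ell(s)}. \tag{3.11}$$
As $\lambda\to0$, we have $d(s)\to\infty$, and (2.1) and (3.11) give
$$D(\lambda)=d(s)+O(\log d(s)),\qquad\ell(s)=O\big((\log\tfrac1\lambda)^{3/4}\big),\qquad\lambda\varphi(\lambda)\to0. \tag{3.12}$$

Using (3.7) and (3.12), fix $\rho^*\le\rho_1e^{-CK}$ so small that the following hold:

- $\Omega\subset B_\delta$ and $s(\rho^*)<\delta$;
- $\lambda\varphi(\lambda)\le\delta e^{-R-3}$ for $\lambda\le\rho^*$;
- for every smooth anti-parallel datum with $\xi_0\prec f$,
$$N(\rho)+2R+6\le\ell(s(\lambda))\qquad\text{if }\lambda\le\rho^*\text{ and }|\log(\lambda/\rho)|\le R+1. \tag{3.13}$$

Let $\rho_*\ll\rho^*$; it will be chosen last. Put
$$\Omega'=\{3\rho_*\le\lambda\le\rho^*/2,\ -R-2\le\tau\le\ell(s(\lambda))-R-4\}.$$
Average $\varphi(e^a\lambda)$ against a smooth probability density supported in $0<a<\varepsilon$. Multiply the result by an axisymmetric cutoff that is even in $z$, equals $1$ on $\Omega'$, and is compactly supported in $\Omega\cap\{\lambda>2\rho_*\}$. This gives a smooth function $\zeta_1$ with
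$$\varphi(e^\varepsilon\lambda)\mathbf 1_{\Omega'}\le\zeta_1\le\varphi(\lambda)\mathbf 1_\Omega .$$
It is subordinate to $f$ on $(s(2\rho_*),s(\rho^*))$.

We add a thin pair of test rings. Since $D(0)=\infty$, the profile $f$ is unbounded. Choose $s'$ with $2s'<s(2\rho_*)$ and $f(2s')\ge\delta/(2\rho_*)$. Let $\zeta_2\ge0$ be a smooth axisymmetric bump, even in $z$, that attains its maximum $\delta/(2\rho_*)$ on the circles $r=|z|=\rho_*$. Take its support inside $\{\rho_*/2<r,|z|<2\rho_*\}$ and of measure at most $s'$. Then $\zeta_2$ is subordinate to $f$ on $(s',2s')$.

Set $\xi^\flat=-\operatorname{sgn}(z)(\zeta_1+\zeta_2)$. Since $(\xi^\flat)^*\le\min\{f,1/\rho_*\}$, all the claims in part 1 hold.

**Step 2: most of the window is filled from $\Omega'$.** Take a datum as in part 2. Fix $t_0\in[0,T]$ and a scale
$$3e^{R+1}\rho_*\le\rho\le e^{-2}\rho^*. \tag{3.14}$$
Solve $\bar\tau'=-S(\rho e^{2\bar\tau},t)$ backward from $\bar\tau(t_0)=0$. The sign and monotonicity of $S$ give $0\le\bar\tau\le N(\rho)$ on $[0,t_0]$. Define
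$$Z=\{e^{-R}\rho\le\lambda\le\rho,\ |\tau|\le R\},\qquad Z_t=\{|\log(\lambda/\rho)|\le R+1,\ |\tau-\bar\tau(t)|\le R+1\}.$$
On $Z_t$, the radius $|y|$ is comparable to $\rho e^{2\bar\tau}\le\rho_1$, with constants depending only on $R$. By (2.7), a trajectory satisfies
$$\Big|\frac d{dt}\log\lambda\Big|+\Big|\frac d{dt}(\tau-\bar\tau)\Big|\le2\mathcal E+C_R\bar\mu \tag{3.15}$$
while it lies in $Z_t$. By (2.10), the integral of the right side over $Z_t$ is at most $C_R\bar\mu\rho^3$.

Follow backward the particles that lie in $Z$ at time $t_0$. Call such a particle *bad* if $\log\lambda$ or $\tau-\bar\tau$ moves by more than $\varepsilon$ during $[0,t_0]$. Until this first happens, the particle stays in $Z_t$. The time integral of $(2\mathcal E+C_R\bar\mu)\mathbf 1_{Z_t}$ along a bad trajectory is therefore at least $\varepsilon$.

The flow preserves volume, so the bad particles have measure at most $C_R\eta\rho^3/\varepsilon$. We choose $\eta_\varepsilon$ so that this is at most $\varepsilon e^{-R}\rho^3$.

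By (3.13) and (3.14), every other particle $y\in Z$ started in $\Omega'$. Its initial $\lambda$-coordinate was at most $e^\varepsilon\lambda(y)$. Hence $\hat\xi(y,t_0)\ge\varphi(e^{2\varepsilon}\lambda(y))$. Since $\hat\xi\ge0$ everywhere,
$$b(\rho,t_0)\ge12\pi(1-\varepsilon)k_0\,\rho\int_{e^{-R}}^1x^2w(x)\,\varphi(e^{2\varepsilon}x\rho)\,dx-C\varepsilon\,e^{-R}\rho\,\varphi(e^{-R}\rho). \tag{3.16}$$

**Step 3: summation over scales.** Integrate (3.16) against $d\rho/\rho$ over the range (3.14). Because $\lambda\varphi(\lambda)\le1$, changing the limits of an integral of $\varphi$ by factors depending on $R$ costs at most $C_R$. Also $\int_{e^{-R}}^1xw(x)\,dx\ge1-\varepsilon$. Thus
$$S(\rho_*,t_0)\ge(1-C\varepsilon)\,12\pi k_0\int_{\rho_*}^{\rho^*}\varphi(\lambda)\,d\lambda-C_R .$$
By (3.11) and (2.5),
$$12\pi k_0\int_{\rho_*}^{\rho^*}\varphi\,d\lambda=k_0\int_{s(\rho_*)}^{s(\rho^*)}\frac{f(s)}{\lambda^2\ell(s)}\,ds\ge\frac34c_*\int_{s(\rho_*)}^{s(\rho^*)}\frac{f(s)s^{-2/3}}{\ell(s)^{1/3}}\,ds .$$
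Since $d'(s)=-f(s)s^{-2/3}$ almost everywhere, the last expression equals
$$(1+2C_0\varepsilon)^{-1/3}\,\frac{(c_*T)^{3/4}}T\Big(d(s(\rho_*))^{3/4}-d(s(\rho^*))^{3/4}\Big).$$
Let $P=(c_*TD(\rho_*))^{3/4}$, which tends to infinity as $\rho_*\to0$. By (3.12) and (3.7), for all sufficiently small $\rho_*$,
$$S(\rho_*,t)\ge(1-C\varepsilon)P/T\quad\text{on }[0,T],\qquad N(\rho_*)\le2P .$$
The required smallness does not depend on the datum.

**Step 4: the test rings.** Let $x_t$ be a trajectory starting on $r=z=\rho_*$, where $|\omega_0|\ge\delta/2$. For $t\in[(1-\varepsilon)T,T]$, Lemma 3.1 gives
$$\log\big(r(x_t)/\rho_*\big)\ge(1-C\varepsilon)P,\qquad|x_t|\le\rho_*e^{6P}.$$
Since $P=O((\log\frac1{\rho_*})^{3/4})$, we can take $\rho_*$ so small that $\rho_*e^{6P}<\delta$ and $\log(2/\delta)<\varepsilon P$. Part 2 now follows from (1.2). ∎

### 3.6. Proof of Theorem 1.1

If $3TM\le\varepsilon^2$, then (3.1) holds for every $\rho_1$. Letting $\rho_1\to\infty$ in (3.8), we find that every trajectory off the axis satisfies
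$$\Big|\log\frac{r(T)}{r(0)}\Big|\le(1+C\varepsilon)\,\nu^{1/4}\big(c_*TD(r(T))\big)^{3/4}+C\varepsilon^{-2}. \tag{3.17}$$
Take $f=\xi_0^*$, so that $M=\|\xi_0\|_{3,\infty}$ and $D\le\|\xi_0\|_{3,1}$. Part 2 follows from (1.2) after renaming $\varepsilon$.

For part 1, fix $\varepsilon=\varepsilon_0$ and divide $[0,t]$ into $n=\lceil3tM/\varepsilon_0^2\rceil$ intervals of length $T=t/n$. On each interval, the logarithm of the amplification is at most $C(T\|\xi_0\|_{3,1})^{3/4}$. This follows from (3.17) if $T\|\xi_0\|_{3,1}\ge1$, and from (1.4) otherwise. The sum over the intervals is $Cn^{1/4}(t\|\xi_0\|_{3,1})^{3/4}$, as required.

For part 3, use the vanishing profile
$$f(s)=s^{-1/3}\big(\log\tfrac1s\big)^{-1}\mathbf 1_{(0,e^{-3})}(s),$$
which has $D(0)=\infty$. Apply Proposition 3.4 with $T=t$ and $\varepsilon=\delta=1/n$, and let $\xi_0^n=\xi^\flat$. Then $(\xi_0^n)^*\le f\mathbf 1_{(0,1/n)}$, and the stated norms tend to zero. Moreover, $D(\rho_*)\to\infty$ and
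$$\log\|\omega^n(t)\|_\infty\ge(1-o(1))\big(c_*tD(\rho_*)\big)^{3/4},\qquad\|\xi_0^n\|_{3,1}\le D(\rho_*)+3 .$$
Part 2 supplies the matching upper bound. ∎

## 4. Instantaneous Blow-Up

### 4.1. A Stability Lemma

We use the weak–strong stability estimate [Li, §4.4], [DS, Appendix B]. If $u$ is admissible and $\tilde u$ is the solution with a smooth datum, then
$$\|u(t)-\tilde u(t)\|_2\le\|u_0-\tilde u_0\|_2\,\exp\int_0^t\|\nabla\tilde u(t')\|_\infty\,dt'. \tag{4.1}$$

**Lemma 4.1.** *Let $\tilde u$ be the solution with a smooth datum, let $I$ be a compact time interval, and let $G>0$ be continuous on an open set $O$. Suppose that for each $t\in I$ we have $|\operatorname{curl}\tilde u(t)|>G$ somewhere in $O$. Then there is $\sigma>0$ with the following property. If $u$ is admissible and $\|u_0-\tilde u_0\|_2\le\sigma$, then the bound $|\operatorname{curl}u(t)|\le G$ on $O$ fails at every $t\in I$ at which $u$ is defined.*

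*Proof.* For each $t\in I$ there is a vector field $\phi\in C_c^\infty(O)$ with
$$\int\tilde u(t)\cdot\operatorname{curl}\phi>\int G|\phi|+1 .$$
The same $\phi$ works for nearby times, so finitely many fields cover $I$. If $\sigma$ is small, (4.1) shows that at each $t\in I$ one of these fields satisfies $\int u(t)\cdot\operatorname{curl}\phi>\int G|\phi|$. ∎

### 4.2. Proof of Theorem 1.2-(1)

Let $\xi_0^j$ be the convolution of $\xi_0\mathbf 1_{\{r>1/j,\ |z|>1/j\}}$ with a nonnegative radial mollifier of radius $j^{-2}$. These data are smooth, and they are anti-parallel if $\omega_0$ is. They satisfy
$$\xi_0^j\prec f,\qquad\|\omega_0^j\|_\infty\le2\|\omega_0\|_\infty,\qquad\|\xi_0^j\|_2\le\|f\|_2<\infty .$$
Also $\omega_0^j\to\omega_0$ in $L^{6/5}$, so $u_0^j\to u_0$ in $L^2$.

We pass to the limit as in [BC1, §4.3]. The energy and $\|\xi^j\|_2$ are conserved. Hence $u^j$ is bounded in $L^\infty_t(L^2\cap H^1_{\rm loc})$, and $\partial_tu^j$ is bounded in $L^\infty_tH^{-3}$. A subsequence converges in $C([0,T];L^2_{\rm loc})$ for every $T$. The limit is a global admissible solution, axisymmetric without swirl. Since $\xi^j$ converges weakly in $L^2$, the limit also solves the transport equation for $\xi$.

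At each time the vorticities converge as distributions. Pointwise bounds that are uniform in $j$ therefore pass to the limit, and it remains to prove such bounds.

Fix $t>0$, and divide $[0,t]$ into $n=\lceil3tM/\varepsilon_0^2\rceil$ equal intervals. Let $r_0,\dots,r_n$ be the radii of a trajectory of $u^j$ at the division points. By (3.17) and (2.1),
$$D(r_{i-1})\le D(r_i)+C_{t,M}\big(1+D(r_i)^{3/4}\big).$$
It follows that $D(r_i)\le2D(r_n)+C_{t,M}$ for all $i$. Summing (3.17) over the intervals and using (1.2) proves (1.5).

If $f$ is vanishing, then for any $t$ and $\varepsilon$ we can choose $\rho_1$ with $t\mu(\rho_1)\le\varepsilon^2$. Estimate (3.8) with $T=t$ holds uniformly in $j$. Since $D(r)\to\infty$ as $r\to0$, it gives
$$\beta(u(t))\le(1+C\varepsilon)\,\nu^{1/4}(c_*t)^{3/4}.$$
Let $\varepsilon\to0$. ∎

### 4.3. Proof of Theorem 1.2-(2)

We may assume $\delta\le1$.

**Step 1: vanishing profiles.** Let $(T_n,\varepsilon_n)$ list all pairs of positive rationals with $\varepsilon_n$ small enough for Proposition 3.4, each pair appearing infinitely often. Put
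$$I_n=[(1-\varepsilon_n)T_n,T_n],\qquad\beta_n=(1-C\varepsilon_n)(c_*T_n)^{3/4}.$$

Starting from $\xi_0^{(0)}=0$ and $s_0=1$, we construct smooth anti-parallel data $\xi_0^{(n)}$ and numbers $s_n,\sigma_n>0$. Each $\xi_0^{(n)}$ will be supported away from the origin and subordinate to $f$ on $(s_n,\infty)$.

At stage $n$, apply Proposition 3.4 with parameters $T_n$, $\varepsilon_n$ and $\delta_n$, and set $\xi_0^{(n)}=\xi_0^{(n-1)}+\xi^\flat$. Choose $\delta_n<\min\{2^{-n}\delta,s_{n-1}\}$ so small that $B_{\delta_n}$ misses the support of $\xi_0^{(n-1)}$ and, for $n\ge2$,
$$\|u_0^{(n)}-u_0^{(n-1)}\|_2\le C\|r\xi^\flat\|_{6/5}\le2^{-n}\min_{i<n}\sigma_i. \tag{4.2}$$
The sum is subordinate to $f$ on $(s_n,\infty)$ for some $s_n>0$.

By Proposition 3.4-(2), the solution $u^{(n)}$ satisfies the hypothesis of Lemma 4.1 with
$$I=I_n,\qquad O=B_{\delta_n}\cap\{r>0\},\qquad G=\exp\big(\beta_nD(r)^{3/4}\big).$$
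Let $\sigma_n$ be the number given by that lemma. This completes stage $n$.

Set $\omega_0=\lim_n r\xi_0^{(n)}$. The added pieces have disjoint supports, and the $n$-th is supported in $B_{\delta_n}$ and bounded by $\delta_n$. Hence $\omega_0$ has the required regularity, support and size, and $\xi_0^*\le f$. By (4.2), $\|u_0-u_0^{(n)}\|_2\le\sigma_n$ for every $n$.

Let $u$ be any admissible solution with this datum, and fix $t>0$. Given a small rational $\varepsilon$, choose a rational $T\in[t,t/(1-\varepsilon)]$. The pair $(T,\varepsilon)$ occurs infinitely often, and $\delta_n\to0$. Lemma 4.1 therefore gives
$$\beta(u(t))\ge(1-C\varepsilon)(c_*t)^{3/4}.$$
Letting $\varepsilon\to0$ proves the claim for vanishing profiles.

**Step 2: arbitrary profiles.** Repeat the construction with $\varepsilon_n=\varepsilon$ equal to a fixed small absolute constant. At stage $n$, apply Proposition 3.4 to the profile
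$$f_n=\max\big\{\theta_nf,\ \min\{f,f(s_{n-1})\}\big\},\qquad\theta_n=\min\Big\{1,\frac{\eta_\varepsilon}{4T_nM}\Big\}.$$
This profile lies between $\theta_nf$ and $f$. It equals $f$ on $(s_{n-1},\infty)$ and $\theta_nf$ near $0$. Its associated functions therefore satisfy
$$T_n\mu_n(0+)\le3T_n\theta_nM<\eta_\varepsilon,\qquad D_n\ge\theta_nD.$$
The datum $\xi_0^{(n)}$ is subordinate to $f_n$, and hence to $f$. The argument of Step 1 now applies with $\beta_n=\frac12(c_*\theta_nT_n)^{3/4}$. Since $\theta_n\ge c/(1+T_nM)$, we obtain $\beta(u(t))\ge c\,(t/(1+tM))^{3/4}$. ∎

### 4.4. Proof of Corollary 1.3

For part 1, let $f=\min\{g,s^{-1/3}\}\mathbf 1_{(0,1)}$. We claim that $D(0)=\infty$. This is clear if $f=g$ near $0$. Otherwise $g(s_j)>s_j^{-1/3}$ along a sequence $s_j\to0$. Then $f\ge s_j^{-1/3}$ on $(s_j/2,s_j)$, and each such interval contributes at least $1/2$ to $D(0)$. Theorem 1.2-(2) now applies.

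For part 2, take $f=\xi_0^*$. Hölder's inequality gives
$$D(r)\le C_{\omega_0}\big(1+\log_+\tfrac1r\big)^{1-1/q}.$$
The upper bound follows from (1.5), whose proof did not use $D(0)=\infty$.

For optimality, use the profile that equals
$$\delta\,s^{-1/3}\big(\log\tfrac1s\big)^{-1/q}\big(\log\log\tfrac1s\big)^{-1}$$
for small $s$ and is zero otherwise. Then $\xi_0^*\le f$ implies $\|\xi_0\|_{3,q}\le C_q\delta$. As $r\to0$, the function $D(r)$ is comparable to $(\log\frac1r)^{1-1/q}/\log\log\frac1r$. A bound with an exponent smaller than $\gamma_q$ would therefore give $\beta(u(t))=0$. For the datum of Theorem 1.2-(2), this is impossible at every $t>0$. ∎
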